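\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\B}{\mathcal{B}}

\begin{document}
\title{Self-mapping Degrees of $n$-Manifolds, $n\ge 4$
\footnotetext{\textbf{Keywords:} self-mapping degree, realization, recursively enumerable set}
\footnotetext{\textbf{Subject class:} 55M25, 57R65, 20F10}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For each $n\ge 5$, the sets of self-mapping degrees of closed oriented $n$-manifolds are exactly the recursively enumerable multiplicative sets of integers containing $0$ and $1$. In dimension $4$, every such set with no non-zero even member occurs. For each $n\ge 4$, the sets of degrees of maps between two closed oriented $n$-manifolds are exactly the recursively enumerable sets containing $0$.
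\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

For closed, connected, oriented $n$-manifolds $M$ and $N$, let $D(M,N)$ be the set of degrees of maps $M\to N$, and put $D(M)=D(M,M)$. The set $D(M)$ contains $0$ and $1$ and is {\it multiplicative}, that is, closed under products.

Sun, Wang, Wu and Zheng \cite{SWWZ} used geometrization to list the sets $D(M)$ in dimension $3$. Their answer is given by congruences and quadratic forms. In higher dimensions the manifolds cannot be listed, but one can still ask for the list of the sets.

The problem of deciding which multiplicative sets have the form $D(M)$ is posed in \cite[Problem 1.5]{NSTWW1}, and the corresponding problem for $D(M,N)$ in \cite[Problem 1.1]{NWW}. Both papers show by counting that some sets do not occur. L\"oh and Uschold found the following restriction \cite[Proposition A.1]{LU}.

\medskip
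{\bf Theorem 1.0} {\it For closed, connected, oriented manifolds $M$ and $N$ of the same dimension, the set $D(M,N)$ is recursively enumerable.}
\medskip

We show that from dimension $5$ on for $D(M)$, and from dimension $4$ on for $D(M,N)$, there is no further restriction.

\subsection{Main Results}

All the manifolds realizing the sets below are smooth and connected.

\begin{thm}\label{self}
Let $A\subset\Z$.

(1) Let $n\ge5$. Then $A=D(M)$ for some closed oriented $n$-manifold $M$ if and only if $A$ is recursively enumerable, multiplicative, and contains $0$ and $1$.

(2) If $A$ has these properties, there is a closed oriented $4$-manifold $M$ such that $D(M)\subset A$ and $D(M)$ contains every odd member of $A$. In particular $D(M)=A$ if all non-zero members of $A$ are odd.
\end{thm}

\begin{thm}\label{pair}
Let $A\subset\Z$ and $n\ge4$. Then $A=D(M,N)$ for some closed oriented $n$-manifolds $M$ and $N$ if and only if $A$ is recursively enumerable and contains $0$.
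\end{thm}

Theorem \ref{self} (1) fails for $n=3$ by \cite{SWWZ}; see \cite[Example 1.6]{NSTWW1}. We do not know whether it holds for $n=4$ when $A$ has non-zero even members. Parity enters our proof only in Lemma \ref{power}. Nor do we know whether Theorem \ref{pair} holds for $n=3$.

\subsection{Comments on earlier work and plan of the paper}

Every finite set containing $0$ is of the form $D(M,N)$. This was proved by Costoya, Mu\~noz and Viruel in dimension $3$ \cite{CMV}, and extended to all $n\ge3$ in \cite{NSTWW1,NSTWW2}; see the survey \cite{Ne}. The closest result for infinite sets is that of Costoya, Mu\~noz, Valverde-Morales and Viruel \cite{CMVV}. They realize as $D(M,N)$, in dimensions depending on the set, all sets obtained from additive submonoids of $\Z$ by finitely many sums and products, and the products of these with finite sets containing $0$. For self-maps, \cite[Question 2.5]{NSTWW1} asks whether even one infinite geometric progression, together with $0$ and $1$, occurs.

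Our manifolds are made from a manifold with fundamental group $G$ by gluing in $S^1\times Y$, with $Y$ hyperbolic, along a loop $a\in G$. A self-map of degree $d\ne0$ forces an endomorphism of $G$ with $a\mapsto a^d$. Conversely, suitable epimorphisms with $a\mapsto a^d$ are realized with the help of branched coverings. Automorphisms would not be enough: if two automorphisms send $a$ to $a^4$ and to $a^8$, then a third sends it to $a^2$. So we use non-Hopfian groups.

Several ingredients are classical. The use of trivial relators to turn Tietze moves into diffeomorphisms is Markov's \cite{Ma}. The finitely generated group with large center in Section 4.1 is modelled on examples of P. Hall \cite{Ha1}. Producing a non-Hopfian group by killing a central subgroup which an automorphism moves properly into itself is an idea of Hall \cite{Ha2} and Abels \cite{Ab}. Recursively enumerable sets enter through Higman's embedding theorem \cite{Hi}.

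Section 2 gives examples. Section 3 reduces the problem to group theory, Section 4 constructs the groups, and Section 5 proves Theorems \ref{self} and \ref{pair}. For groups acting on trees we refer to \cite{Se}.

\section{Examples}

{\bf Example 2.1} For every integer $d$, the set $\{0,1,d,d^2,\dots\}$ is $D(M)$ for an $n$-manifold $M$, for each $n\ge5$, and also for $n=4$ if $d$ is odd. This answers \cite[Question 2.5 (2)]{NSTWW1}.

\medskip
{\bf Example 2.2} Let $b,c>0$. The set $\{0,1\}\cup\{b+ck\mid k\ge0\}$ is multiplicative exactly when $b^2\equiv b \bmod c$. So this congruence decides whether it is a self-mapping degree set; compare \cite[Question 2.5 (1)]{NSTWW1}.

\medskip
{\bf Example 2.3} Take a recursively enumerable set of odd primes which is not recursive, and let $A$ consist of $0$, $1$ and all products of these primes. For each $n\ge4$ we get a single closed $n$-manifold $M$ for which no algorithm decides whether a given integer lies in $D(M)$. Thus effective formulas for $D(M)$ are impossible already in dimension $4$.

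\medskip
{\bf Example 2.4} In each dimension $n\ge4$, every arithmetic progression containing $0$, and every geometric progression together with $0$, is of the form $D(M,N)$. This answers \cite[Problems 1.6 and 1.8]{NWW}, including the case of progressions such as $\{-1,0,1,2,\dots\}$ left open in \cite{CMVV}. The set consisting of $0$ and the primes occurs as well.

\section{Mapping degrees for manifolds built from presentations}

Fix $n\ge4$. Fix also a closed oriented hyperbolic $(n-1)$-manifold $Y$ with $D(Y)=\{0,1\}$. Such manifolds exist in every dimension $\ge3$ by \cite[Lemma 3.5]{NSTWW1}, which rests on \cite{BL} and an observation of Weinberger. Put $\pi=\pi_1(Y)$. Let $Y^\circ$ be $Y$ minus an open ball, and identify $\partial Y^\circ$ with $S^{n-2}$ preserving orientation.

\subsection{The manifolds}

\begin{lem}[\cite{RW}; {\cite[Lemma 3.8]{SWWZ}}]\label{sum}
If $M_1\to N_1$ and $M_2\to N_2$ are $\pi_1$-surjective maps of the same degree $d$ between closed oriented $n$-manifolds, then $d\in D(M_1\#M_2,N_1\#N_2)$.
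\end{lem}

Let $\eta$ be the Hopf line bundle over $S^2$, let $X_j$ be the unit sphere bundle of $\eta^{\otimes j}\oplus\mathbb{R}^{n-3}$, and put $X=X_0\#X_1$. Then $X$ is simply connected and contains a $2$-sphere on which $w_2$ is non-zero.

\begin{lem}\label{X}
$D(X)=\Z$.
\end{lem}

\begin{proof}
The manifold $X_j$ depends only on the parity of $j$, and it has an orientation reversing diffeomorphism. For $d>0$, pulling back gives a map $X_{jd}\to X_j$ of degree $d$, and the fiberwise $d$-th power gives a map $X_j\to X_{jd}$ of degree $d$. So for odd $d$ we have maps $X_0\to X_0$ and $X_1\to X_1$ of degrees $\pm d$, and for even $d$ we have maps $X_0\to X_1$ and $X_1\to X_0$ of degrees $\pm d$. Apply Lemma \ref{sum}.
\end{proof}

\begin{defn}
Let $\x$ be a finite set of letters, $R$ a finite list of words in $\x$, and $w$ one more word. The manifold $B(\x)=(\#_{\x}\,S^1\times S^{n-1})\#X$ has fundamental group free on $\x$. Choose in it disjoint, positively oriented tubes $S^1\times D^{n-1}$ whose cores represent $w$ and the words in $R$. Replace each tube for $R$ by $D^2\times S^{n-2}$, and the tube for $w$ by $S^1\times Y^\circ$. Denote the result by $M(\x\,|\,R;w)$.
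\end{defn}

\begin{lem}\label{moves}
The oriented diffeomorphism type of $M(\x\,|\,R;w)$ does not depend on the tubes. It is unchanged by the following moves.

(a) Replace a relator by a word equal to it modulo the other relators, or replace $w$ by a word equal to it in $\langle\x\,|\,R\rangle$.

(b) Add a new letter $y$ and a relator $yu^{-1}$, where $u$ is a word in $\x$.
\end{lem}

\begin{proof}
Since $n\ge4$, homotopic links are isotopic, and each circle has two framings. Consider a homotopy of one component to itself which sweeps a small arc over a sphere with $w_2\ne0$. By general position it can be made an isotopy missing the other components. The normal spaces of the moving circle form a bundle over a torus with $w_2\ne0$, so the isotopy interchanges the two framings. Thus, in any oriented $n$-manifold with a summand $X$, a framed link is determined up to isotopy by the homotopy classes of its components.

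This gives the first assertion. It also gives (a), by performing the surgeries for the other relators first. Move (b) adds a cancelling pair of a $1$-handle and a $2$-handle.
\end{proof}

\subsection{Construction of maps}

\begin{lem}\label{power}
Given $\x$ and $R$, there is an integer $\ell\ge0$ such that for all words $z,w$ and all $d\ne0$ there is a map of degree $d$
$$M(\x\,|\,R,z^d;w^d)\,\#\,\ell X\longrightarrow M(\x\,|\,R,z;w).$$
If $n\ge5$ or $d$ is odd, the summand $\ell X$ can be omitted.
\end{lem}

\begin{proof}
We leave out the summand $X$ of $B(\x)$ on both sides and construct a $\pi_1$-surjective map. Lemmas \ref{sum} and \ref{X} then restore this summand. Define $\chi:D^2\to D^2$ by $\chi(re^{i\theta})=re^{id\theta}$.

\smallskip
{\it Case 1: $n\ge5$.} Let $H$ be the orientable $(n-1)$-dimensional handlebody with one $1$-handle for each letter. Then
$$\partial(H\times D^2)=(H\times S^1)\cup(\partial H\times D^2)=\#_{\x}\,S^1\times S^{n-1}.$$
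The self-map $f=\mathrm{id}\times\chi$ of this manifold has degree $d$ and induces the identity on $\pi_1$.

As $\dim\partial H\ge3$, we can represent $R$ by disjoint circles in $\partial H\times\{0\}$. Each has a tube $S^1\times D^{n-1}$, with $D^{n-1}$ a small round ball in $\mathbb{R}^{n-3}\times\mathbb{C}$, which is its own preimage under $f$. On this tube $f=\mathrm{id}\times q$, where $q(s,u)=(s,\chi(u))$. So $f$ extends over the replacing piece $D^2\times S^{n-2}$ as $\mathrm{id}\times q$.

Represent $w$ by a loop $\gamma:S^1\to\mathrm{int}\,H$, and choose a smooth family of small embeddings $e_t:D^{n-1}\to\mathrm{int}\,H$ centered at $\gamma(t)$. In the target use the tube
$$(t,x)\mapsto(e_t(x),t)\in H\times S^1,$$
with $e_t$ chosen to make it positively oriented. Its preimage is the positively oriented tube $(t,x)\mapsto(e_{t^d}(x),t)$, whose core represents $w^d$. In these coordinates $f(t,x)=(t^d,x)$, and this formula extends over $S^1\times Y^\circ$. Treat $z$ in the same way, using a disjoint loop, and extend over $D^2\times S^{n-2}$ by $\chi\times\mathrm{id}$.

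Preimages of points outside the tubes have not changed, so the resulting map has degree $d$. It is $\pi_1$-surjective, because it is so on the complement of the tubes and is the identity on $\{1\}\times Y^\circ$.

\smallskip
{\it Case 2: $n=4$.} Now $\partial H$ is a surface, and the curves representing $R$ may have double points. Near each double point take the boundary connected sum of $H$ with a solid Klein bottle, and label its core by a new letter. A disc about the double point becomes a disc with two crosscaps, whose cores both represent the new letter. Make the two strands disjoint by passing them through the first crosscap, and take the core of the second crosscap as an additional relator. By Lemma \ref{moves} this changes neither of the two manifolds in the statement. All relators other than $z$ and $z^d$ are now disjoint simple closed curves in the boundary of a possibly non-orientable handlebody $H'$. Let $\ell$ be the number of one-sided curves among them.

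Let $W$ be the $D^2$-bundle over $H'$ whose monodromy is complex conjugation along orientation reversing loops and trivial along the others. It is an orientable $5$-dimensional handlebody with one $1$-handle for each letter. Since $\chi$ commutes with conjugation, $f$ is defined on $\partial W$ as before. We treat $z$, $w$ and the two-sided curves as in Case 1, taking the loops for $z$ and $w$ in $H$.

The boundary of the tube about a one-sided curve is the mapping torus of $\rho(s,u)=(-s,\bar u)$ on a round sphere $S^2\subset\mathbb{R}\times\mathbb{C}$, and there $f$ is induced by $q$. Note that $\rho=r_\pi$, where $r_\theta$ is the rotation through $\theta$ about the real axis of $\mathbb{C}$.

Suppose $d$ is odd. Let $q':S^2\to S^2$ multiply the angle about this axis by $d$, so that $q'r_\theta=r_{d\theta}q'$. Both $q$ and $q'$ have degree $d$, commute with $\rho$, and fix the two poles. They are $\rho$-equivariantly homotopic. Indeed, we can make them agree on a meridian by a homotopy fixing the poles, and hence, equivariantly, on the opposite meridian. The two remaining hemispheres are interchanged by $\rho$, which preserves orientation. So their difference classes in $\pi_2(S^2)$ are equal. The sum of these classes is $\deg q-\deg q'=0$, so both vanish.

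Now trivialize the mapping torus by the path $r_{\pi t}$ in the source and by $r_{d\pi t}$ in the target, $0\le t\le1$. For these framings $q'$ induces $\mathrm{id}\times q'$ on $S^1\times S^2$. Hence $f$ extends over $D^2\times S^2$.

Suppose $d$ is even, and use any framings. The piece $D^2\times S^2$ is obtained from its boundary by attaching a $2$-cell and a $4$-cell. So the given map from the boundary to $D^2\times S^2\simeq S^2$ extends over the complement of a ball, with an obstruction in $\pi_3(S^2)=\Z$. A class $c\in H^2(X)$ defines a map from $X$ minus a ball to $S^2$ whose Hopf invariant on the boundary is $c^2$, up to a fixed sign. The intersection form of $X=(S^2\times S^2)\#\mathbb{C}P^2\#\overline{\mathbb{C}P^2}$ represents every integer. Therefore the map extends to $(D^2\times S^2)\#X\to D^2\times S^2$. This uses $\ell$ copies of $X$ in all.
\end{proof}

Let $G=\langle\x\,|\,R_0\rangle$ be a finite presentation, and let $k=|\x|+|R_0|$. Write $1^j$ for a list of $j$ trivial words. For $g\in G$ put
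$$M_g=M(\x\,|\,R_0,1^{k+1};g).$$
The point of the next result is that the number of trivial relators is independent of $\phi$ and $d$.

\begin{prop}\label{exist}
There is an integer $\ell\ge0$ with the following property. Let $d\ne0$, and let $\phi:G\to G$ be an epimorphism whose kernel is normally generated by an element $z$ with $z^d=1$. Then for every $w\in G$ there is a map $M_{w^d}\#\ell X\to M_{\phi(w)}$ of degree $d$. If $n\ge5$ or $d$ is odd, the summand $\ell X$ can be omitted.
\end{prop}

\begin{proof}
Write $z$ and $w$ as words, and put $R=(R_0,1^k)$. Since $z^d=1$ in $G$, we have $M_{w^d}\cong M(\x\,|\,R,z^d;w^d)$. By Lemma \ref{power} it remains to identify $M(\x\,|\,R,z;w)$ with $M_{\phi(w)}$.

The elements $y_i=\phi(x_i)$ give a second presentation $G=\langle\y\,|\,R_0(\y),z(\y)\rangle$, in which $w(\y)=\phi(w)$. Choose words with $y_i=u_i(\x)$ and $x_i=u_i'(\y)$ in $G$. The lists
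$$R_1=\bigl(R_0(\x),\ y_iu_i(\x)^{-1}\bigr),\qquad R_2=\bigl(R_0(\y),\ z(\y),\ x_iu_i'(\y)^{-1}\bigr)$$
have $k$ and $k+1$ members, and each presents $G$ on the generators $\x,\y$. By Lemma \ref{moves},
\begin{align*}
M_{\phi(w)}&\cong M(\x,\y\,|\,R_1,1^{k+1};w(\y))\cong M(\x,\y\,|\,R_1,R_2;w(\y))\\
&\cong M(\x,\y\,|\,1^k,R_2;w(\y))\cong M(\y\,|\,R(\y),z(\y);w(\y)).\qedhere
\end{align*}
\end{proof}

\subsection{Restrictions on degrees}

Call $g\in G$ {\it stable} if it has infinite order and every $h\in G$ with $hg^mh^{-1}\in\langle g\rangle$ for some $m\ne0$ commutes with $g$. For stable $g$ we have
$$\Gamma_g:=\pi_1(M_g)=G*_{g=t}(\langle t\rangle\times\pi),$$
where $t$ is the circle factor of $S^1\times Y$. Killing $\pi$ gives a retraction $\Gamma_g\to G$. Let $\alpha_g\in H_n(\Gamma_g)$ be the image of $[S^1\times Y]$. By Mayer--Vietoris, $H_n(\Gamma_g)=H_n(G)\oplus\Z\alpha_g$. Let $\lambda:H_n(\Gamma_g)\to\Z$ be the coefficient of $\alpha_g$.

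\begin{prop}\label{restrict}
Let $g$ be stable.

(1) The image of $[M_g]$ in $H_n(\Gamma_g)$ is $\alpha_g$.

(2) If $\psi:\langle t\rangle\times\pi\to\Gamma_g$ is a homomorphism with $\lambda(\psi_*[S^1\times Y])=m\ne0$, then $\psi(t)$ is conjugate to $g^m$.
\end{prop}

\begin{proof}
(1) Attaching $2$-handles and one round handle $S^1\times D^{n-1}\times[0,1]$ gives a bordism from $B(\x)\sqcup(S^1\times Y)$ to $M_g$ with fundamental group $\Gamma_g$. The manifold $B(\x)$ contributes $0$, because its fundamental group is free.

(2) Let $J$ be the image of $\psi$. Then $\psi(t)$ is central in $J$. Since $m\ne0$, we have $H_n(J;\Q)\ne0$, and $J$ is not conjugate into $G$. Consider the Bass--Serre tree of $\Gamma_g$.

If $\psi(t)$ fixes no vertex, then $J$ acts on its axis with cyclic kernel. So $J$ is polycyclic of Hirsch length at most $2$, and $H_n(J;\Q)=0$. If $\psi(t)$ fixes exactly one vertex, then $J$ fixes it too. After conjugation $J\subset\langle t\rangle\times\pi$ and $\psi(t)\notin\langle t\rangle$. Non-trivial elements of $\pi$ have cyclic centralizers, so $J$ embeds in $\Z^2$, and again $H_n(J;\Q)=0$.

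Thus $\psi(t)$ fixes an edge, and after conjugation $\psi(t)=g^e$. Here $e\ne0$, because $H_n(\pi)=0$. By stability and the normal form in amalgams, the centralizer of $g^e$ in $\Gamma_g$ is
$$\Gamma'=C_G(g)*_{g=t}(\langle t\rangle\times\pi).$$
So $J\subset\Gamma'$. As $n-1\ge3$, the Mayer--Vietoris sequence of $\Gamma'$ lets us write
$$\psi_*[Y]=e'[Y]+[S^1]\times c+c',\qquad c\in H_{n-2}(Y),\quad c'\in H_{n-1}(C_G(g)).$$
Since $t$ is central in $\Gamma'$, multiplication $\mu:\langle t\rangle\times\Gamma'\to\Gamma'$ is a homomorphism, and $\psi_*[S^1\times Y]=e\,\mu_*([S^1]\times\psi_*[Y])$. The three terms above contribute $ee'\alpha_g$, zero, and a class from $H_n(G)$. Hence $m=ee'$.

Composing $\psi|_\pi$ with the retraction $\Gamma'\to\pi$ which kills $C_G(g)$ shows that $e'\in D(Y)=\{0,1\}$. Therefore $e=m$.
\end{proof}

\section{Groups with prescribed endomorphisms}

Let $V=\Q[T,T^{-1}]$. Throughout this section fix a computable sequence
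$$\mu_i=d_iT^{\epsilon_i}\quad(i\ge1),\qquad d_i\in\Z\setminus\{0\},\quad\epsilon_i\in\{0,1\},$$
such that $\epsilon_i=0$ whenever $d_i=\pm1$. Let $\Sigma\subset V$ be the multiplicative monoid generated by the $\mu_i$. Fix also a finite set $\B=\{b_0,\dots,b_r\}\subset V\setminus\{0\}$. For Theorem \ref{self} only the case $\mu_i=d_i$, $\B=\{1\}$ is needed.

\begin{thm}\label{group}
There are a finitely presented group $G$ and an injective homomorphism $(V,+)\to G$, written $\xi\mapsto a^\xi$, with the following properties.

(1) For each $i$ there is an epimorphism $\phi_i:G\to G$ with $\phi_i(a^\xi)=a^{\mu_i\xi}$ for all $\xi$, whose kernel is normally generated by an element $z_i$ with $z_i^{d_i}=1$.

(2) Each $a^\xi$ with $\xi\ne0$ is stable.

(3) Let $\phi$ be an endomorphism of $G$ and let $b\in\B$. Suppose $\phi(a^b)$ is conjugate to $a^\xi$ with $\xi\ne0$. Then $\xi\in\Sigma\B$. Moreover $\phi(G)$ centralizes no conjugate of any $a^{\xi'}$ with $\xi'\ne0$.
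\end{thm}

\subsection{A module and a finitely generated group}

Let $\mathbb{N}=\{1,2,\dots\}$. Let $\Omega$ be the rational vector space of functions on $\mathbb{N}\times\Z$ having as a basis the characteristic functions of the points and of the columns $\mathbb{N}\times\{j\}$. Let $\zeta$ be the characteristic function of $\mathbb{N}\times\{0\}$, and $\delta_i$ that of the point $(i,0)$.

Let $C$ be the free abelian group on $c_1,c_2,\dots$, let $S$ be the free group on $s,\tau$, and put $K=C\times S$. Define an action of $K$ on $V\oplus\Omega$ as follows.
\begin{itemize}
\item On $V$, the element $c_i$ multiplies by $\mu_i$, and $S$ acts trivially.
\item On $\Omega$, the element $c_i$ multiplies the values on the row $\{i\}\times\Z$ by $d_i$ and keeps the others.
\item $(sf)(i,j)=f(i,j-1)$.
\item $(\tau f)(i,0)=f(i,0)+f(i,i)$, and $(\tau f)(i,j)=f(i,j)$ for $j\ne0$.
\end{itemize}
The operators $s$ and $\tau$ act row by row, so they commute with each $c_i$. Put
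$$Z_0=\Z S\cdot\zeta,\qquad Z=V\oplus\Z K\cdot\tfrac12\zeta.$$

\begin{lem}\label{module}
(1) Both $c_i\zeta$ and $d_ic_i^{-1}\zeta$ lie in $Z_0$.

(2) Let $k\in K$. Then $\frac12k\zeta\notin Z_0$. If $k\zeta\in Z_0$, then $k$ acts on $V$ as multiplication by an element of $\Sigma$.
\end{lem}

\begin{proof}
We have $\delta_i=\tau s^i\zeta-s^i\zeta\in Z_0$. Now (1) follows from $c_i\zeta=\zeta+(d_i-1)\delta_i$ and $d_ic_i^{-1}\zeta=d_i\zeta+(1-d_i)\delta_i$.

Since $Z_0$ is $S$-invariant, in (2) we may assume $k=\prod c_i^{n_i}$. The functions in $Z_0$ are integer valued, while $(k\zeta)(i,0)=d_i^{n_i}$. This value is $1$ for large $i$, so $\frac12k\zeta\notin Z_0$. If $k\zeta\in Z_0$, then for each $i$ either $n_i\ge0$ or $\mu_i=d_i=\pm1$. So $\prod\mu_i^{n_i}=\prod\mu_i^{|n_i|}\in\Sigma$.
\end{proof}

Let $Q=(\Z\wr\Z)\times S$, a finitely generated torsion-free group. Embed $K$ in $Q$ by sending $c_i$ to the $i$-th basis element of the base group of $\Z\wr\Z$. Let $q_0$ be the shift of $\Z\wr\Z$, so that the cosets $Kq_0^j$ are distinct. Take a computable list $\xi_1,\xi_2,\dots$ of all elements of $V$. Define $\beta:Q\to Z$ by
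$$\beta(kq_0^{j})=k(\xi_j+\tfrac12\zeta)\quad(j\ge1),\qquad\beta(kq_0^{-j})=k(b_j+\zeta)\quad(0\le j\le r)$$
for $k\in K$, and $\beta=0$ elsewhere. Then $\beta$ is computable, its values generate $Z$, and $\beta(kq)=k\beta(q)$. By Lemma \ref{module} (2),
\begin{equation}\label{beta}
\text{if }\xi\in V\setminus\{0\}\text{ and }\beta(q)\in\xi+Z_0,\text{ then }\xi\in\Sigma\B.
\end{equation}

Extend $\langle q,q'\rangle=\beta(q^{-1}q')$ to a bilinear map $\Z Q\times\Z Q\to Z$. Let $\mathcal H$ be the group $\Z Q\times\Z Q\times Z$ with product
$$(f,g,z)(f',g',z')=(f+f',\ g+g',\ z+z'+\langle f,g'\rangle).$$
With $[x,x']=xx'x^{-1}x'^{-1}$, we have
\begin{equation}\label{comm}
[(q,0,z),(0,q',z')]=\beta(q^{-1}q')\qquad(q,q'\in Q).
\end{equation}
The group $Q$ acts on $\mathcal H$ by left multiplication on the first two coordinates. Put $U=\mathcal H\rtimes Q$. The subgroup $Z$ is central in $U$. By (\ref{comm}), $U$ is generated by $Q$, $v_1=(1,0,0)$ and $v_2=(0,1,0)$, so it is finitely generated.

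Since $\beta(kq)=k\beta(q)$, the formulas
$$\theta_k(f,g,z)=(fk^{-1},g,kz),\qquad\theta_k|_Q=\mathrm{id}$$
define an action of $K$ on $U$ by automorphisms. Regarding $k$ as an element of $Q\subset U$,
\begin{equation}\label{theta}
\theta_k(v_1)=k^{-1}v_1k,\qquad\theta_k(v_2)=v_2.
\end{equation}
Multiplication and equality in $U\rtimes_\theta K$ are computable, so this group has a recursively enumerable presentation on countably many generators. By Higman's theorem \cite{Hi}, every such group embeds in a finitely presented group. Fix a finitely presented group $\Lambda\supset U\rtimes_\theta K$ and a second copy $\Lambda'$ of it.

\subsection{The group $G$ and its epimorphisms}

Let $\Delta:U\to U\times U$ be the diagonal, let $S$ act on $U\times U$ by $\theta\times\theta$, and put
$$\widetilde E=(U\times U)\rtimes S,\qquad E=\widetilde E/\Delta(Z_0),\qquad a^\xi=\Delta(\xi)\in E\quad(\xi\in V).$$
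Here $\Delta(Z_0)$ is the normal closure of $\Delta(\zeta)$ in $\widetilde E$. The map $\xi\mapsto a^\xi$ embeds $V$ in the center of $E$. The subgroups
$$L=(U\times1)\rtimes S,\qquad L'=(1\times U)\rtimes S,\qquad\langle\Delta v_1\rangle,\qquad\langle\Delta v_2\rangle$$
of $\widetilde E$ meet $\Delta(Z_0)$ trivially, so they embed in $E$. The quotient of $E$ by the image of $Z\times Z$ is torsion-free. Hence
\begin{equation}\label{torsion}
\text{the elements of finite order in $E$ form an abelian subgroup.}
\end{equation}

Let $F$ be the simple Mathieu group of order $7920=2^4\cdot3^2\cdot5\cdot11$, and let $y\in F$ have order $11$. All automorphisms of $F$ are inner, and $y$ is not conjugate to $y^{-1}$ \cite{At}. Let $g_1$ and $g_2$ generate cyclic groups of orders $7$ and $13$, and put
$$P_j=F*\langle g_j\rangle,\qquad h_j=yg_j\in P_j\qquad(j=1,2).$$
These groups will force the relevant endomorphisms to preserve the conjugacy classes of $\Delta v_1$ and $\Delta v_2$.

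\begin{defn}
Let $G$ be the fundamental group of the star-shaped tree of groups with center $E$ and four leaves. The leaves $\Lambda$ and $\Lambda'$ are attached by identifying their subgroups $U\rtimes_\theta S$ with $L$ and $L'$ respectively. The leaves $P_1$ and $P_2$ are attached by $h_j=\Delta v_j$. Define $\widetilde G$ in the same way with $\widetilde E$ in place of $E$.
\end{defn}

Thus $G$ is the quotient of $\widetilde G$ by the normal closure of $\Delta(\zeta)$. The group $\widetilde E$ is obtained from $L*L'$ by identifying the two copies of $s$ and of $\tau$, and by making the finitely many generators of the first copy of $U$ commute with those of the second. So $\widetilde G$ and $G$ are quotients of $\Lambda*\Lambda'*P_1*P_2$ by finitely many relations. In particular $G$ is finitely presented.

\begin{proof}[Proof of Theorem \ref{group} (1)]
For $c\in C$ define $\psi_c:\widetilde G\to\widetilde G$ on the vertex groups as follows.
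\begin{itemize}
\item On $\widetilde E$ it is $\theta_c\times\theta_c$ on $U\times U$ and the identity on $S$.
\item On each of $\Lambda$ and $\Lambda'$ it is conjugation by $c$, taken in the factor $K$ of $U\rtimes_\theta K$.
\item On $P_1$ it is $x\mapsto\Delta(c)^{-1}x\Delta(c)$, with $c$ taken in $Q$. On $P_2$ it is the identity.
\end{itemize}
These definitions agree on $L$ and $L'$ because $c$ commutes with $S$, and on $h_1,h_2$ by (\ref{theta}). As $\psi_c$ fixes $\Delta(Q)$ pointwise, it is an automorphism with inverse $\psi_{c^{-1}}$.

By Lemma \ref{module} (1), $\psi_{c_i}(\Delta\zeta)\in\Delta(Z_0)$. So $\psi_{c_i}$ induces an epimorphism $\phi_i$ of $G$, and $\phi_i(a^\xi)=a^{\mu_i\xi}$. Its kernel is normally generated by the image $z_i$ of $\psi_{c_i}^{-1}(\Delta\zeta)=\Delta(c_i^{-1}\zeta)$. By the same lemma, $z_i^{d_i}=1$ in $G$.
\end{proof}

Let $\mathcal T$ be the Bass--Serre tree of $G$, and let $o$ be the vertex with stabilizer $E$.

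\begin{proof}[Proof of Theorem \ref{group} (2)]
For $\xi\ne0$, the element $a^\xi$ is central in $E$ and lies in none of the four edge groups. So $o$ is its only fixed vertex. An element of $G$ conjugating $a^\xi$ to some $a^{\xi'}$ must therefore fix $o$. Hence it lies in $E$ and commutes with the whole image of $V$.
\end{proof}

This argument also shows that the centralizer of $a^\xi$ in $G$ is $E$ for every $\xi\ne0$.

\subsection{Arbitrary endomorphisms of $G$}

Put $\bar L=(U/Z_0)\rtimes_\theta S$. The two projections $U\times U\to U$ induce homomorphisms $p,p':E\to\bar L$. Both send $a^\xi$ to $\xi$, and $p(L')=p'(L)=S$.

\begin{lem}\label{rigid}
Let $j\in\{1,2\}$, and let $\kappa:P_j\to G$ be a homomorphism with $x=\kappa(h_j)\in E$. Suppose $[x,x']=a^\xi$ for some $x'\in E$ and $\xi\ne0$. Then $\kappa$ is injective on $F$, and $x$ is conjugate to $h_j$ in $E$.
\end{lem}

\begin{proof}
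Since $[x^m,x']=a^{m\xi}$, the element $x$ has infinite order. So $u=\kappa(y)$ and $u'=\kappa(g_j)$ are both non-trivial. As $F$ is simple, $\kappa$ is injective on $F$.

\smallskip
{\it Step 1: $x$ is not conjugate in $E$ into $L$ or $L'$.} Otherwise, conjugating and applying $p'$ or $p$, we get $[\sigma,\bar x]=\xi$ for some $\sigma\in S$ and $\bar x\in\bar L$. Write $\bar x=(f,g,z)\,q\,\sigma'$ with $q\in Q$ and $\sigma'\in S$. Comparing third coordinates in $\sigma\bar x\sigma^{-1}=\xi\bar x$ gives $\sigma z-z\in\xi+Z_0$. This is impossible, since $S$ acts trivially on $V$ and $Z_0\subset\Omega$.

\smallskip
{\it Step 2: reduction to $P_j$.} Each of $u$, $u'$ and $x=uu'$ fixes a vertex of $\mathcal T$. Hence they fix a common vertex $\nu$ \cite[I.6.5]{Se}. By (\ref{torsion}), $\nu\ne o$. The element $x$ fixes the path from $o$ to $\nu$. By Step 1, after conjugating by an element of $E$, the first edge of this path ends at the vertex with stabilizer $P_i$ for some $i\in\{1,2\}$. Then $x=h_i^m$ with $m\ne0$.

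The subgroup $\langle h_i\rangle$ is malnormal in $P_i$. Indeed, in the tree of the free product $P_i$, the stabilizer of the axis of $h_i$ acts faithfully on that axis. It contains no reflection, because $h_i$ and $h_i^{-1}$ differ in the abelianization, and $h_i$ has the least possible translation length $2$. So this stabilizer is $\langle h_i\rangle$.

It follows that $x$ fixes no second edge of $\mathcal T$ at the vertex of $P_i$, so this vertex is $\nu$. Thus $u,u'\in P_i$, and the order of $u'$ forces $i=j$. The edge groups at $\nu$ are torsion-free, so $\nu$ is the only vertex fixed by $u$. The finite group $\kappa(F)$ fixes some vertex and contains $u$. Hence it lies in $P_j$, where it is conjugate to $F$. All automorphisms of $F$ are inner, so $u$ is conjugate to $y$ in $P_j$.

\smallskip
{\it Step 3: $m=1$.} The element $uu'$ is conjugate in $P_j$ to a cyclically reduced word $y'\omega g'\omega^{-1}$. Here $y'$ is conjugate to $y$ in $F$, the element $g'\in\langle g_j\rangle$ is non-trivial, and $\omega$ is a reduced word, possibly empty. This word must be a cyclic permutation of $(yg_j)^m$, in which no letter occurs together with its inverse. So $\omega$ is empty, $m=\pm1$, and $y'=y^m$. Since $y$ is not conjugate to $y^{-1}$ in $F$, we get $m=1$.
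\end{proof}

\begin{proof}[Proof of Theorem \ref{group} (3)]
After conjugation $\phi(a^b)=a^\xi$. Then $\phi(E)$ centralizes $a^\xi$, so $\phi(E)\subset E$. Say $b=b_j$, and put $e=\Delta(q_0^{-j})$. By (\ref{comm}),
$$[h_1,eh_2e^{-1}]=\Delta(b+\zeta)=a^b\quad\text{in }E.$$
So $x_1=\phi(h_1)$ and $x_2=\phi(eh_2e^{-1})$ lie in $E$ and satisfy $[x_1,x_2]=a^\xi$. By Lemma \ref{rigid}, they are conjugate in $E$ to $h_1$ and $h_2$ respectively. Hence $p(x_1)$ and $p(x_2)$ are conjugate in $\bar L$ to $v_1$ and $v_2$, which means that
$$p(x_1)=(q,0,*),\qquad p(x_2)=(0,q',*)$$
for some $q,q'\in Q$. By (\ref{comm}), $\beta(q^{-1}q')\in\xi+Z_0$. So $\xi\in\Sigma\B$ by (\ref{beta}).

Lemma \ref{rigid} also shows that $\phi(G)$ contains a copy of $F$. By (\ref{torsion}), $\phi(G)$ lies in no conjugate of $E$. So it centralizes no conjugate of any $a^{\xi'}\ne1$.
\end{proof}

\section{$D(M)$ and $D(M,N)$ for $n\ge4$}

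The conditions in Theorems \ref{self} and \ref{pair} are necessary by Theorem 1.0. We prove that they are sufficient.

\subsection{$D(M)$}

\begin{proof}[Proof of Theorem \ref{self}]
Let $d_1,d_2,\dots$ be a computable enumeration of $A\setminus\{0\}$, with repetitions allowed. Apply Theorem \ref{group} with $\mu_i=d_i$ and $\B=\{1\}$, so that $\Sigma\B=A\setminus\{0\}$. Write $a=a^1$, choose a finite presentation of $G$, and let $M=M_a$.

The element $w=a^{1/d_i}$ satisfies $w^{d_i}=a=\phi_i(w)$. By Proposition \ref{exist}, $d_i\in D(M)$ if $n\ge5$ or $d_i$ is odd.

Conversely, let $f:M\to M$ have degree $m\ne0$. By Proposition \ref{restrict} (1), $f_*\alpha_a=m\alpha_a$. By Proposition \ref{restrict} (2), $f_*(a)$ is conjugate to $a^m$ in $\Gamma_a$. Composing $f_*|_G$ with the retraction $\Gamma_a\to G$ gives an endomorphism of $G$ which sends $a$ to a conjugate of $a^m$. By Theorem \ref{group} (3), $m\in A$.
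\end{proof}

\subsection{$D(M,N)$}

\begin{proof}[Proof of Theorem \ref{pair}]
Let $d_1,d_2,\dots$ be a computable enumeration of $\{1\}\cup(A\setminus\{0,-1\})$. Put $\mu_i=d_iT$ if $d_i\ne1$, and $\mu_i=1$ otherwise. Put
$$\B=\{1\}\cup\{\epsilon T\mid\epsilon\in A\cap\{1,-1\}\}.$$
For a non-zero integer $m$ we then have $mT\in\Sigma\B$ if and only if $m\in A$.

Take $G$ from Theorem \ref{group} and $\ell$ from Proposition \ref{exist}. Let
$$N=M_{a^T},\qquad M'=(\#_{b\in\B}\,M_{a^b})\,\#\,\ell X.$$
Choose a finite generating set of each $\Gamma_{a^b}$. Let $M$ be obtained from $M'$ by surgery on circles representing the commutators of generators from different factors. Both $M$ and the trace of these surgeries have fundamental group $\prod_b\Gamma_{a^b}$. By Proposition \ref{restrict} (1), the image of $[M]$ in the homology of this group is $\sum_b\alpha_{a^b}$.

First we show $A\subset D(M,N)$. For each $b$, the pinch map $M'\to M_{a^b}\#\ell X$ kills the commutators, so it extends over the trace. This gives a degree one map $M\to M_{a^b}\#\ell X$. For $d_i\ne1$, Proposition \ref{exist} with $\phi=\phi_i$ and $w=a^{1/d_i}$ gives a map $M_{a^1}\#\ell X\to N$ of degree $d_i$. For $\epsilon\in A\cap\{1,-1\}$, the same proposition with $\phi=\mathrm{id}$ and $w=a^T$ gives a map $M_{a^{\epsilon T}}\#\ell X\to N$ of degree $\epsilon$.

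Now let $f:M\to N$ have degree $m\ne0$. Then $m=\sum_bm_b$, where $m_b=\lambda(f_*\alpha_{a^b})$. Let $\varphi_b$ be the composition
$$G\subset\Gamma_{a^b}\subset\pi_1(M)\stackrel{f_*}{\longrightarrow}\Gamma_{a^T}\longrightarrow G.$$
If $m_b\ne0$, then $\varphi_b(a^b)$ is conjugate to $a^{m_bT}$ by Proposition \ref{restrict} (2). So $m_b\in A$ by Theorem \ref{group} (3). For $b\ne b'$ the images of $\varphi_b$ and $\varphi_{b'}$ commute. By the last assertion of Theorem \ref{group} (3), at most one $m_b$ is non-zero. Hence $m\in A$, and $D(M,N)=A$.
\end{proof}

\end{document}
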